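\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FO}{\mathsf{L}}
\newcommand{\FC}{\mathsf{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\code}{\mathcal{C}}
\newcommand{\gen}{\mathcal{G}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\unit}{\mathbf{e}}
\newcommand{\Alg}{\mathbb{A}}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\lev}{lev}

\title{Optimal Lower Bounds on Quantifier Depth and\\ Weisfeiler--Leman Refinement Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

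\begin{document}
\maketitle

\begin{abstract}
We show that the largest number of refinement steps that the $k$-dimensional Weisfeiler--Leman algorithm takes on an $n$-vertex graph is $(\Theta(n/k))^{k-1}$. The implied constants are absolute, and $k$ may be anything from $2$ to a constant fraction of $n$. For fixed $k$ the answer is thus $\Theta(n^{k-1})$, where the best previous lower bound was $\Omega(n^{k/2})$, and for $k$ linear in $n$ it is $2^{\Theta(n)}$. The lower bound comes from pairs of sparse graphs that differ in $(k+1)$-variable first-order logic, but only at this quantifier depth, even if counting quantifiers are allowed. We also determine how much extra variables help: for fixed $k$ and $1\le c\le k/2$, the worst-case depth with $k+c$ variables is $\Theta(n^{k-c})$.

Our graphs encode a counter whose value is spread over $k$ pebbles by an error-detecting code.
\end{abstract}

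\section{Introduction}\label{sec:intro}

A first-order sentence can reuse its variables, and so a few of them go a long way. Let $\FO^k$ denote first-order logic with $k$ variable names. For instance, the $\FO^3$ sentence
\begin{equation}
\forall x\forall y\,\exists z\,\bigl(Exz\wedge\exists x\,(Ezx\wedge Exy)\bigr)
\end{equation}
says that any two vertices of a graph are joined by a walk of length~$3$. Longer walks cost more nested quantifiers, but no more variables. The logic $\FC^k$ additionally has counting quantifiers $\exists^{\ge i}x$. Whether two $n$-vertex graphs agree on all sentences of $\FO^k$ or $\FC^k$ can be tested in time $n^{O(k)}$~\cite{IL90}, which makes these logics basic tools in the study of graph isomorphism.

\subsection{Quantifier Depth}

Suppose that two $n$-element structures differ in $\FC^{k+1}$. How deeply must the quantifiers be nested in a sentence that tells them apart? A counting argument gives the upper bound $O(n^k)$. Berkholz and Nordstr\"om~\cite{BN23} proved the first super-linear lower bound, namely $n^{\Omega(k/\log k)}$, for structures of arity $\Theta(k)$ and for $k$ up to about $n^{1/12}$. The strongest lower bound known so far is $\Omega(n^{k/2})$ for fixed $k$, due to Grohe, Lichter, Neuen, and Schweitzer~\cite{GLNS25}. Our main result gives the right exponent, on graphs, and for up to a linear number of variables. Graphs are simple, undirected, and uncoloured unless we say otherwise.

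\begin{theorem}\label{thm:main}
There is a constant $\varepsilon>0$ such that for all integers $k,n$ with $2\le k\le\varepsilon n$ there are two $n$-vertex graphs, with at most $6n$ edges each, that are distinguished in $\FO^{k+1}$ but agree on all $\FC^{k+1}$ sentences of quantifier depth at most $(\varepsilon n/k)^{k-1}$.
\end{theorem}

We will see next that only the value of $\varepsilon$ in this bound can be improved.

\subsection{The Weisfeiler--Leman Algorithm}

For $k\ge2$, the \emph{$k$-dimensional Weisfeiler--Leman algorithm} ($k$-WL) colours the $k$-tuples of elements of a structure. The initial colour $\chi_0(\vec v)$ is the atomic type of $\vec v$. A \emph{refinement step} computes
\begin{equation}
\chi_{r+1}(\vec v)=\Bigl(\chi_r(\vec v),\ \bigl\{\!\!\bigl\{\bigl(\chi_r(\vec v[w/1]),\dots,\chi_r(\vec v[w/k])\bigr) : w\text{ an element}\bigr\}\!\!\bigr\}\Bigr),
\end{equation}
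where $\vec v[w/i]$ is $\vec v$ with $w$ in position $i$ and the double braces denote a multiset. The algorithm \emph{takes $r$ steps} if $r$ is minimal such that $\chi_r$ and $\chi_{r+1}$ induce the same partition. It distinguishes two structures if some colour occurs a different number of times in them. This happens exactly when the structures differ in $\FC^{k+1}$, and refinement steps correspond to quantifier depth~\cite{CFI92}. Non-constant dimension is also of interest, since Babai's isomorphism test~\cite{Bab16} lets $k$ grow with $n$.

\begin{theorem}\label{thm:wl}
There are constants $\varepsilon,K>0$ such that for all integers $k,n$ with $2\le k\le\varepsilon n$, the largest number of steps that $k$-WL takes on an $n$-vertex graph is at least $(\varepsilon n/k)^{k-1}$ and at most $(Kn/k)^{k-1}$. The same is true for $n$-element structures of arity at most $k$.
\end{theorem}

In particular, the worst case is $\Theta(n^{k-1})$ for every fixed $k\ge2$, and it is $2^{\Theta(n)}$ for $k=\lfloor\varepsilon n/2\rfloor$. The upper bound is due to D\"oring and Neuen~\cite{DN26} when $k$ is small compared to $n$, and we extend it to the remaining range.

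Additional variables can reduce the depth. Our last theorem says that, up to $3k/2$ variables, each of them saves exactly a factor of $n$ in the worst case.

\begin{theorem}\label{thm:tradeoff}
Fix integers $k,c$ with $1\le c\le k-1$.
\begin{enumerate}[label=(\alph*)]
\item For all large $n$ there are two $n$-vertex graphs that are distinguished in $\FO^{k+1}$, but for which every distinguishing $\FC^{k+c}$ sentence has quantifier depth $\Omega_k(n^{k-c})$.
\item If $c\le k/2$, then any two $n$-vertex graphs that are distinguished in $\FC^{k+1}$ are distinguished by a $\FC^{k+c}$ sentence of quantifier depth $O_k(n^{k-c})$.
\end{enumerate}
\end{theorem}

\subsection{Previous Bounds}

Cai, F\"urer, and Immerman~\cite{CFI92} showed that distinguishing two graphs can require a linear number of variables. By applying their construction to a long grid, F\"urer~\cite{Fur01} proved that $k$-WL can take $\Omega(n)$ steps. Berkholz and Nordstr\"om~\cite{BN23} obtained their bound by means of Razborov's hardness condensation~\cite{Raz16}, and Grohe, Lichter, and Neuen~\cite{GLN25} improved it to $n^{\Omega(k)}$, again for structures of large arity. The bound $\Omega_k(n^{k/2})$ of~\cite{GLNS25} was the first super-linear one for graphs. With some loss it extends to $k=O(n^{1/2-\delta})$. De Rezende, Fleming, Janett, Nordstr\"om, and Pang~\cite{dRF25} made that construction robust, proving Theorem~\ref{thm:tradeoff}(a), for graphs distinguished by $k$-WL, with the exponent $k/(c+1)$. Our exponent $k-c$ is larger for every $c<k-1$.

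On the other side, Kiefer and Schweitzer~\cite{KS19} showed that the trivial bound is not tight for $2$-WL, and Lichter, Ponomarenko, and Schweitzer~\cite{LPS19} used chains of matrix algebras to reach $O(n\log n)$. This method was extended in~\cite{GLN25} to give $O(kn^{k-1}\log n)$ steps for $k$-WL, and depth $O(k^2n^{\lfloor k/2\rfloor+1}\log n)$ with $\lceil3(k+1)/2\rceil$ variables. Recently, D\"oring and Neuen~\cite{DN26} proved the bound $5(n-1)$ for $k=2$, which matches F\"urer's, and the bound $O(n^{k-1}/(k-2)!+n^{k-2})$ for $k\ge3$. Chains of $\Omega_k(n^{k-1})$ ever finer stable colourings were constructed in~\cite{GLN25}, but they are not runs of the algorithm. To our knowledge, the correct exponent was open for every $k\ge3$, for graphs as well as for $k$-ary structures.

\subsection{Discussion of Techniques}

Like the lower bounds above, ours uses graphs that encode XOR formulas. The overall plan is the one of~\cite{Fur01,GLNS25}. There is a long corridor with $k$ rows, and its two ends demand different parities. To expose the contradiction, the first player in a pebble game must carry a parity from one end to the other, with one pebble in each row and one pebble to spare. Whenever his pebbles fail to block the corridor, his opponent can change the parity. The idea of making the corridor much longer than the formula, by reusing variables within each row, is due to~\cite{GLNS25}; see also~\cite{dRF25}. There the rows are periodic, and each factor of the total period is shared by two rows. The position in the corridor is thus stored twice, which leads to the exponent $k/2$.

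We store the position as a $k\times h$ binary matrix whose rows sum to zero. A row has $2^h$ possible values, there are $2^{(k-1)h}$ positions, and no row can change on its own. Three ideas make this work.

First, we name the variables by vectors over $\F_2$, in such a way that the corridor becomes a walk in a vector space. Every linear form that is constant on the walk satisfies all clauses of the corridor. The second player needs no other assignments, and so linear algebra replaces the analysis of separators in a grid.

Second, we run through the matrices by a depth-first traversal of a tree. A row must know which entry is about to change, and this threatens to multiply its size by $kh$. However, while the traversal works on column $j$, all later columns are zero, so that the costs form a geometric series. Also, only four rows need this information at any time. The corridor therefore has size $O(k2^h)$.

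Third, we close each end with a gadget of size $O(k)$, obtained from the duality between treewidth and brambles~\cite{ST93}. This is what allows $k$ to be linear in $n$.

For Theorem~\ref{thm:tradeoff}(a) we replace the parity check by a Reed--Solomon code. Our upper bounds follow the algebraic method of~\cite{LPS19,GLN25} and use results from the preprint~\cite{DN26}. The lower bounds do not depend on those results.

\subsection{Outline of This Paper}

Section~\ref{sec:prelims} introduces the pebble game and the translation from formulas to graphs. In Section~\ref{sec:lemmas} we state the technical lemmas and derive the theorems from them. Section~\ref{sec:walks} turns walks into formulas, and Section~\ref{sec:counters} constructs the walks. We list some open problems in Section~\ref{sec:conclusion}. The upper bounds are proved in Appendix~\ref{app:upper}.

\section{From XOR Formulas to Graphs}\label{sec:prelims}

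An \emph{XOR clause} of \emph{width} $m\ge1$ is an equation $y_1+\dots+y_m=b$ over $\F_2$ in $m$ distinct variables. A \emph{$w$-XOR formula} $F$ is a set of clauses of width at most $w$. The variables and clauses of $F$ are its \emph{objects}, and the \emph{size} of $F$ is the number of objects. A variable \emph{covers} itself, a clause covers the variables in it, and a set of objects covers whatever its members cover.

We use a variant of the game in~\cite{BN23} in which clauses can be pebbled too. Such variants are standard; see, for instance, \cite{LV26}. A position in the \emph{$\ell$-pebble game} on $F$ consists of a set $P$ of at most $\ell$ objects and an assignment to the variables covered by $P$ that satisfies all clauses in $P$. Initially $P$ is empty. In each round, Player~1 chooses a set $P'\subseteq P$ with $|P'|<\ell$ and an object $o$. Player~2 must produce a position on $P'\cup\{o\}$ in which the variables covered by $P'$ keep their values. If she cannot, Player~1 has won. We say that Player~1 \emph{wins the game} if he can force this to happen eventually, and that Player~2 \emph{survives $r$ rounds} if she has a strategy for answering in each of the first $r$ rounds.

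The next lemma is the construction of~\cite{CFI92}, followed by a removal of colours.

\begin{lemma}\label{lem:graphs}
Let $F$ be a $w$-XOR formula of size $M\ge3$ and let $n\ge2^{w+1}M$. There are $n$-vertex graphs $G_0,G_1$ with at most $(w+1)n$ edges each such that the following holds for all $\ell\ge3$.
\begin{enumerate}[label=(\alph*)]
\item If Player~1 wins the $\ell$-pebble game on $F$, then $G_0$ and $G_1$ are distinguished in $\FO^\ell$.
\item If Player~2 survives $r$ rounds of the $\ell$-pebble game on $F$, then $G_0$ and $G_1$ agree on all $\FC^\ell$ sentences of quantifier depth at most $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each object $o$ gives a \emph{class} of vertices $(o,\beta)$, where $\beta$ is an assignment to the variables covered by~$o$. For a variable we take both assignments. For a clause with right-hand side $b$ we take the assignments with sum $0$ in $G_0$ and those with sum $b$ in $G_1$. A clause vertex $(C,\beta)$ is joined to $(y,\beta(y))$ for every variable $y$ in $C$. So far the graphs are bipartite.

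Next we add \emph{markers}: a path $m_0,m_1,\dots,m_M$ and an apex adjacent to all vertices of this path. For $j\ge1$ we join $m_j$ to all vertices of the $j$th class. Finally, we pad with isolated vertices. The numbers of vertices and edges are as claimed.

The markers are exactly the vertices that lie in a triangle. The apex is the only marker adjacent to all other markers, and $m_0$ is the only other marker all of whose neighbours are markers. Proceeding along the path, we can define each $m_j$, and hence each class, by an $\FO^3$ formula that works in both graphs. For~(a) we may therefore treat the classes as colours, and it suffices to let Spoiler win the usual $\ell$-pebble game for $\FO^\ell$~\cite{Imm82} on the coloured graphs. When Player~1 asks for $o$, Spoiler pebbles $(o,0)$ in $G_0$, and Duplicator must answer with some $(o,\beta_o)$ in $G_1$. As long as her current answers agree on common variables, they form a position in the game on $F$. So at some point two of them disagree on a variable $y$. Spoiler keeps these two pebbles and pebbles $(y,0)$. This vertex is equal or adjacent to each of his two vertices, and Duplicator has no matching answer.

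For~(b) we use the bijective game for $\FC^\ell$~\cite{Hel96}. In each round Spoiler lifts a pair of pebbles, Duplicator names a bijection, and Spoiler puts the pair on a vertex and its image. Duplicator has to maintain a partial isomorphism for $r$ rounds. Let $P'$ be the set of objects whose classes still carry a pebble after the lifting. For every object $o$, let $\alpha_o$ be the values that Player~2 would give to the variables covered by $o$ if Player~1 chose $P'$ and $o$. Duplicator maps $(o,\beta)$ to $(o,\beta+\alpha_o)$ and fixes all other vertices. If Spoiler picks a vertex in the class of $o$, she records this round in the game on $F$. At all times, the pebbled vertices in the classes are translated by one common assignment. This preserves equality and adjacency.
\end{proof}

We also need two standard facts about structures of arity at most $k$; see~\cite{CFI92} and \cite[Section~2]{GLN25}.
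\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item\label{W1} Two $k$-tuples have the same colour $\chi_r$ if and only if they satisfy the same $\FC^{k+1}$ formulas of quantifier depth at most $r$. Two structures are distinguished by $k$-WL if and only if they are distinguished in $\FC^{k+1}$.
\item\label{W2} If $k$-WL distinguishes two structures and takes $r$ steps on one of them, then they are distinguished by a $\FC^{k+1}$ sentence of quantifier depth at most $r+k+1$.
\end{enumerate}

\section{Technical Lemmas and Proofs of Main Theorems}\label{sec:lemmas}

By Lemma~\ref{lem:graphs}, our task is to find small formulas on which Player~1 wins, but only slowly.

\begin{lemma}[Main technical lemma]\label{lem:main}
There is a constant $K_0$ such that for all integers $k\ge2$ and $h\ge1$ there is a $5$-XOR formula of size at most $K_0k2^h$ on which Player~1 wins the $(k+1)$-pebble game, while Player~2 survives $2^{(k-1)h}$ rounds of it.
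\end{lemma}

The second lemma tolerates more pebbles, at the price of a worse dependence on $k$.

\begin{lemma}\label{lem:robust}
Let $1\le c\le k-1$ and let $q$ be the least power of two with $q\ge k$. For every $h\ge1$ there is a $\max(k,4)$-XOR formula of size $O_k(q^h)$ on which Player~1 wins the $(k+1)$-pebble game, while Player~2 survives $q^{(k-c)h}$ rounds of the $(k+c)$-pebble game.
\end{lemma}

The third lemma collects the upper bounds.

\begin{lemma}\label{lem:upper}
Let $2\le k<n$, and consider $n$-element structures of arity at most $k$.
\begin{enumerate}[label=(\alph*)]
\item If $1\le c\le k/2$, then two such structures that are distinguished in $\FC^{k+1}$ are distinguished by a $\FC^{k+c}$ sentence of quantifier depth at most $10cn^{k-c}+k$.
\item On any such structure $k$-WL takes at most $(Kn/k)^{k-1}$ steps, where $K$ is an absolute constant.
\end{enumerate}
\end{lemma}

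The theorems follow quickly from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_1=64K_0$ and $\varepsilon=1/(8K_1)$. Given $2\le k\le\varepsilon n$, let $h$ be the largest integer with $K_1k2^h\le n$. Then $2^h>4\varepsilon n/k\ge4$. Lemmas~\ref{lem:main} and~\ref{lem:graphs} give two $n$-vertex graphs with at most $6n$ edges that are distinguished in $\FO^{k+1}$ and agree on all $\FC^{k+1}$ sentences up to depth
\begin{equation}\label{eq:slack}
2^{(k-1)h}\ \ge\ 4^{k-1}(\varepsilon n/k)^{k-1}\ \ge\ (\varepsilon n/k)^{k-1}+k .
\end{equation}
The last step uses $4^{k-1}\ge k+1$ and $\varepsilon n/k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wl}]
By~\ref{W1}, $k$-WL distinguishes the two graphs just constructed. If it takes $r$ steps on one of them, then $r+k+1>2^{(k-1)h}$ by~\ref{W2}, and so $r\ge(\varepsilon n/k)^{k-1}$ by~\eqref{eq:slack}. The upper bound is Lemma~\ref{lem:upper}(b).
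\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
For~(a), take the largest $h$ for which the size bound in Lemma~\ref{lem:robust} allows us to apply Lemma~\ref{lem:graphs} with $n$ vertices. Then $q^h=\Omega_k(n)$, and hence $q^{(k-c)h}=\Omega_k(n^{k-c})$. Part~(b) is Lemma~\ref{lem:upper}(a).
\end{proof}

We prove Lemmas~\ref{lem:main} and~\ref{lem:robust} in two steps. The first step builds a formula from any walk in a vector space, and isolates a condition under which this formula is hard. The second step constructs walks that meet the condition.

\section{XOR Formulas over Walks in Vector Spaces}\label{sec:walks}

Let $k\ge2$ and let $U=U_1\oplus\dots\oplus U_k$ be a finite vector space over $\F_2$. We call the indices $1,\dots,k$ \emph{rows}. For $z\in U$ we write $z_i\in U_i\subseteq U$ for its component in row $i$.

\begin{definition}[Walk]
A \emph{walk} of \emph{length} $T$ is a sequence $z^0,\dots,z^T$ of distinct vectors in $U$ such that for every row $i$ there is a linear form $\pi_i$ on $U_i$ with $\pi_i(z^t_i)=1$ for all $t$. The vectors $z^t_i$ are the \emph{states} of row~$i$. A pair $\{z^{t-1}_i,z^t_i\}$ of distinct states is a \emph{move} of row $i$. The vectors $z^{t-1}+z^t$ are the \emph{steps} of the walk.
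\end{definition}

\begin{definition}[Core]
The \emph{core} of a walk is the XOR formula that has a variable $[u]$ for every vector $u$ that is a state or a non-zero component of a step, and that consists of
\begin{enumerate}[label=(\alph*)]
\item the \emph{move clause} $[u]+[u']+[u+u']=0$ for every move $\{u,u'\}$, and
\item the \emph{step clause} $\sum_{i:\,\delta_i\ne0}[\delta_i]=0$ for every step $\delta$.
\end{enumerate}
\end{definition}

The move clauses are instances of the linearity test of~\cite{BLR93}. A state, move, or step that occurs many times contributes only once, so the core can be far smaller than $T$. Every variable and every move clause \emph{belongs to} one row. Step clauses belong to no row. Since $\pi_i$ vanishes on the $i$th component of a step, such a component is never a state. Hence a step clause covers no state variable.

Let $\Delta$ be the span of the steps, so that $Z=z^0+\Delta$ is the affine hull of the walk. For a set $S$ of core objects, let $\spn S$ be the span of all $u$ such that $S$ covers $[u]$. This space is the direct sum of its intersections with the $U_i$. We say that $S$ \emph{blocks} if $\spn S\cap Z\ne\emptyset$. We say that $S$ \emph{holds} a vector $z$ if for every row $i$ the component $z_i$ is a state and $S$ covers $[z_i]$.

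\begin{observation}\label{obs:block}
If $S$ blocks, then for every row it contains an object that belongs to this row and covers a state variable. If in addition $|S|\le k$, then $S$ holds every vector in $\spn S\cap Z$.
\end{observation}

\begin{proof}
Let $z\in\spn S\cap Z$. Then $\pi_i(z_i)=1$, so $S$ covers a state variable of row $i$. If $|S|\le k$, then $S$ consists of one state variable or move clause for each row. So $\spn S\cap U_i$ is $\{0,u\}$ or $\{0,u,u',u+u'\}$, where $u,u'$ are covered states. Only these states have $\pi_i=1$.
\end{proof}

Player~2 will be free to change the parity unless the pebbles block. To slow down Player~1, she needs to know how far along the walk a blocking set is.

\begin{definition}[Clock]
An \emph{$(\ell,d)$-clock} for a walk assigns a set $\tau(S)\subseteq\{0,\dots,T\}$ to every set $S$ of at most $\ell$ core objects, in such a way that the following holds.
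\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item\label{C1} We have $\tau(\emptyset)=\emptyset$, and if $S$ holds $z^t$, then $t\in\tau(S)$.
\item\label{C2} If $S'\subseteq S$, then $\tau(S')\subseteq\tau(S)$.
\item\label{C3} If $t,t'\in\tau(S)$, then $|t-t'|\le d$.
\item\label{C4} If $\tau(S)\ne\emptyset$ and $S'\subseteq S$ blocks, then $\tau(S')\ne\emptyset$.
\end{enumerate}
\end{definition}

The rest of this section proves the following lemma.

\begin{lemma}\label{lem:walk}
Consider a walk of length $T$ with an $(\ell,d)$-clock, where $d\ge1$. Suppose that its core has size $m$ and that each step has at most $w$ non-zero components. Then there is a $\max(w,4)$-XOR formula of size $m+O(k)$ on which
\begin{enumerate}[label=(\alph*)]
\item Player~1 wins the $(k+1)$-pebble game, and
\item Player~2 survives $r$ rounds of the $\ell$-pebble game for every $r<T/(2d)$.
\end{enumerate}
\end{lemma}

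We would like to add the two equations
\begin{equation}\label{eq:ends}
\sum_{i=1}^k\,[z^{bT}_i]=b\qquad(b=0,1)
\end{equation}
to the core. They cannot be added as clauses, because a single pebble would then cover $k$ states. Instead we spread each of them over a graph in which $j$ pebbles give access to at most $j$ of the states.

We use two known results. A \emph{bramble} in a graph is a family of connected vertex sets, any two of which intersect or are joined by an edge. Seymour and Thomas~\cite{ST93} proved that a graph of treewidth $k-1$ has a bramble whose members cannot all be hit by fewer than $k$ vertices. Also, cubic expanders have linear treewidth~\cite{GM09}. Hence for every $k$ there is a graph of maximum degree $3$ with $O(k)$ vertices and treewidth at least $k$.

\begin{lemma}\label{lem:gadget}
For every $k\ge2$ there are a connected graph $X$ of maximum degree at most $3$ with $O(k)$ vertices, a tree decomposition of $X$ with bags of size at most $k$, a bag $W$ of size exactly $k$, and sets $R(Y)\subseteq V(X)\setminus Y$ for all $Y\subseteq V(X)$, such that
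\begin{enumerate}[label=(\alph*)]
\item $R(\emptyset)=V(X)$, and every $R(Y)$ is empty or connected,
\item $Y'\subseteq Y$ implies $R(Y)\subseteq R(Y')$, and
\item $|W\setminus R(Y)|\le|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a graph as above. Deleting a vertex lowers the treewidth by at most one, so some connected subgraph $X$ has treewidth exactly $k-1$. Fix an optimal tree decomposition and a bramble as in the theorem of Seymour and Thomas. The bags that meet a given member of the bramble form a subtree, and these subtrees intersect pairwise. So some bag $W$ hits all members, and therefore $|W|=k$.

If $|Y|\ge k$, let $R(Y)=\emptyset$. If $|Y|<k$, then some members of the bramble avoid $Y$. They all lie in one component of $X-Y$, and we let $R(Y)$ be this component. Properties (a) and~(b) are immediate, and so is~(c) for $|Y|\ge k$. For $|Y|<k$, the set $Y\cup(W\cap R(Y))$ hits all members of the bramble. Thus $|Y|+|W\cap R(Y)|\ge k=|W|$, which is~(c).
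\end{proof}

Write $W=\{w_1,\dots,w_k\}$ and take two disjoint copies $X^0,X^1$ of $X$. Our formula $F$ consists of the core, a new variable for every edge of the two copies, and a clause for every vertex $v$ of the two copies. For $v$ in $X^b$, the left-hand side of this clause is the sum of the edges at $v$, plus $[z^{bT}_i]$ if $v=w_i$. The right-hand side is $b$ if $v=w_1$, and $0$ otherwise. The size and width of $F$ are as claimed. For a vertex set $A$ in $X^b$, let $C_A$ be the sum of the clauses of its vertices. Then $C_{V(X)}$ is equation~\eqref{eq:ends}.

\begin{proof}[Proof of Lemma~\ref{lem:walk}(a)]
With $k$ pebbles in use, Player~1 can \emph{shift} one of them by first placing the spare pebble on a new object and then lifting the old pebble. Variables covered by both objects keep their values.

Suppose that he has pebbled $[z^{t-1}_1],\dots,[z^{t-1}_k]$. In every row that changes from $z^{t-1}$ to $z^t$, he shifts the pebble to the corresponding move clause. Then he puts the spare pebble on the step clause. The pebbled clauses force $\sum_i[z^{t-1}_i]=\sum_i[z^t_i]$. He lifts the spare pebble and shifts the others to $[z^t_1],\dots,[z^t_k]$. In this way he can carry the sum from $z^0$ to $z^T$. So for $b=0$ or for $b=1$ he reaches a position in which the $k$ variables of~\eqref{eq:ends} are pebbled and this equation is violated.

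From now on he plays in $X^b$, whose tree decomposition we root at $W$. He shifts the pebble on $[z^{bT}_i]$ to the clause of $w_i$, for every $i$. Now $C_{V(X)}$ is violated and $C_W$ is satisfied. For a component $A$ of $X-W$, the equation $C_A$ contains only the edges leaving $A$, and these are covered. Hence some such $C_A$ is violated.

Suppose in general that the clauses of a bag $B$ are pebbled, and that $C_A$ is violated for a component $A$ of $X-B$ whose vertices occur only in bags below $B$. As $A$ is connected, all bags that meet $A$ lie in the subtree of one child $B'$ of $B$, and all neighbours of $A$ outside $A$ lie in $B\cap B'$. Player~1 keeps the pebbles on $B\cap B'$ and pebbles the rest of $B'$. Then $C_A$ is still violated, and $C_{A\cap B'}$ is satisfied if Player~2 has been able to answer. Since $A\setminus B'$ is a union of components of $X-B'$, the same situation now holds at $B'$. The tree is finite, so eventually Player~2 cannot answer.
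\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walk}(b)]
Assign to every edge of $X$ one of its endpoints. For a set $P$ of objects of $F$, let $Y_b(P)$ be the set of vertices of $X^b$ whose clause is in $P$ or that are assigned to an edge in $P$. Put $R_b(P)=R(Y_b(P))$. The \emph{shadow} $S(P)$ consists of the core objects in $P$ and of all variables $[z^{bT}_i]$ with $w_i\notin R_b(P)$, for $b=0,1$. By Lemma~\ref{lem:gadget}, the shadow is monotone in $P$ and satisfies $|S(P)|\le|P|$. It covers every core variable that $P$ covers.

Player~2 answers according to an assignment $\alpha$ to all variables of $F$, which she updates as the game goes on. If $P$ is the pebbled set after round $j\le r$, she ensures the following.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item\label{I1} There is a linear form $\lambda$ on $U$ that vanishes on $\Delta$ and has $\alpha([u])=\lambda(u)$ for all core variables $[u]$. We write $\varphi$ for the constant value of $\lambda$ on $Z$.
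\item\label{I2} Every $t\in\tau(S(P))$ satisfies $t\le T/2+jd$ if $\varphi=0$, and $t\ge T/2-jd$ if $\varphi=1$.
\item\label{I3} For $b=0,1$, the assignment $\alpha$ satisfies the clause of every vertex of $X^b$ outside $R_b(P)$.
\end{enumerate}
By~\ref{I1} all core clauses are satisfied, and by~\ref{I3} so are all other clauses in $P$. For $j=0$ the all-zero assignment will do.

Suppose that in round $j$ Player~1 passes from $P$ to $P'\subseteq P$ and then to $P''=P'\cup\{o\}$. Let $S,S',S''$ be the three shadows, so that $S'\subseteq S\cap S''$. Player~2 must restore the invariants for $P''$ without changing any variable covered by $P'$.

She first deals with the core. If $\tau(S'')=\emptyset$, she keeps $\lambda$, and~\ref{I2} is void. If $\tau(S')\ne\emptyset$, she also keeps~$\lambda$. In this case $\tau(S)$ and $\tau(S'')$ have a common element by~\ref{C2}, and~\ref{I2} follows from~\ref{C3}. In the remaining case, $S'$ does not block by~\ref{C4}. This means that $z^0\notin\spn{S'}+\Delta$. So there is a linear form $\mu$ that vanishes on $\spn{S'}+\Delta$ and has $\mu(z^0)=1$. She picks some $t\in\tau(S'')$. By choosing between $\lambda$ and $\lambda+\mu$, she arranges that $\varphi=0$ if $t\le T/2$ and $\varphi=1$ otherwise. Again~\ref{I2} follows from~\ref{C3}.

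No variable covered by $S'$ has changed. Hence all violated clauses of $X^b$ are at vertices in $R_b(P')$. If this set is empty, there is nothing more to do in $X^b$. Otherwise it is connected. Flipping the edges of a path inside $R_b(P')$ changes the status of the clauses at the two ends of the path and of no other clause. Moreover, $P'$ covers none of these edges, because every covered edge has an endpoint in $Y_b(P')$.

If $R_b(P'')\ne\emptyset$, she uses such paths to move all violations to one vertex of $R_b(P'')\subseteq R_b(P')$. If $R_b(P'')=\emptyset$, then $S''$ holds $z^{bT}$, and so $bT\in\tau(S'')$ by~\ref{C1}. Since $jd<T/2$, invariant~\ref{I2} gives $\varphi=b$. Thus~\eqref{eq:ends} is satisfied, and the number of violated clauses in $X^b$ is even. She joins them in pairs by paths and so removes all violations. In both cases~\ref{I3} is restored.
\end{proof}

\section{Counters over Error-Detecting Codes}\label{sec:counters}

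We now need long walks with small cores and good clocks. Both of our walks are instances of one counter, which we describe first.

\subsection{The Counter}

Let $q$ be a power of two. We view the matrices $x\in\F_q^{k\times h}$ as a vector space over $\F_2$ and write $x_i$ for the $i$th row of $x$. Suppose that we are given an integer $s\ge1$ and subspaces $\gen_1,\dots,\gen_D$ whose sum is direct. Each $\gen_p$ has the same number $a\ge2$ of elements $g_{p,0},\dots,g_{p,a-1}$. Put $\code_p=\gen_1+\dots+\gen_p$ and $\code=\code_D$, with $\code_0=\{0\}$. The pairs $(p,x)$ with $x\in\code_p$ form a complete $a$-ary tree of height $D$, in which the children of $(p-1,x)$ are the pairs $(p,x+g_{p,b})$. The counter traverses this tree.

Its \emph{control graph} $Q$ has the \emph{main vertices} $(p,b)$ for $0\le p<D$ and $0\le b\le a$, together with $(D,0)$ and $(D,a)$. The \emph{level} of a main vertex is $\lev(p,b)=p$. The main vertices are joined by the following \emph{links}:
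\begin{itemize}
\item for $1\le p\le D$ and $0\le b<a$, one from $(p-1,b)$ to $(p,0)$ and one from $(p-1,b+1)$ to $(p,a)$, both with label $g_{p,b}$;
\item one from $(D,0)$ to $(D,a)$, with label $0$.
\end{itemize}
A link is a path with $s$ edges. Its $s-1$ \emph{inner vertices} are new and have the level of its first vertex. Its last edge $e$ carries the label $g_e$ of the link, and its other edges have $g_e=0$. We regard $Q$ as an undirected graph. It is simple.

A \emph{configuration} is a pair $(\gamma,x)\in V(Q)\times\code$. It is \emph{valid} if $x\in\code_{\lev(\gamma)}$. \emph{Following} an edge $e=\gamma\gamma'$ leads from $(\gamma,x)$ to $(\gamma',x+g_e)$, and we call these two configurations \emph{adjacent}.

\begin{lemma}\label{lem:counter}
\begin{enumerate}[label=(\alph*)]
\item Under adjacency, the valid configurations form a path with $T\ge3sa^D$ edges.
\item Following an edge $\gamma\gamma'$ from a valid configuration $(\gamma,x)$ gives a valid configuration whenever $\lev(\gamma')\ge\lev(\gamma)$. In particular, it does so whenever $\gamma$ is an inner vertex.
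\end{enumerate}
\end{lemma}

\begin{proof}
An edge within a level has label $0$. An edge between levels $p-1$ and $p$ has its label in $\gen_p$, and its end on level $p$ is a main vertex. This gives~(b).

Hence, for a link with first vertex $\gamma$, each valid configuration $(\gamma,x)$ starts a copy of the link that consists of valid configurations. Every valid configuration at an inner vertex, and every adjacency between valid configurations, lies on exactly one such copy. Read $((p,b),x)$ as being at the tree node $(p,x)$ with $b$ of its subtrees finished. At a leaf, read $b=0$ as arriving and $b=a$ as leaving. Then the copies of the links are exactly the transitions of the depth-first traversal: descending to a child, returning from a child, and turning round at a leaf. The traversal visits each valid configuration once. Each of the $a^D$ leaves accounts for three transitions, which gives~(a).
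\end{proof}

To get a walk, we choose for every $\gamma\in V(Q)$ a set of rows that are \emph{active} at $\gamma$. Row $k$ will be active everywhere. Let $U_i=\F_2^{V(Q)\cup\{\bot\}}\oplus\F_q^h$, and denote the unit vectors of the first summand by $\unit_\gamma$ and $\unit_\bot$. We encode a configuration by the vector $\enc(\gamma,x)\in U$ with components
\begin{equation}
\enc(\gamma,x)_i=\begin{cases}(\unit_\gamma,x_i)&\text{if row $i$ is active at $\gamma$,}\\(\unit_\bot,x_i)&\text{otherwise.}\end{cases}
\end{equation}
The encoding is injective. Let $z^0,\dots,z^T$ be the encodings of the valid configurations, in their order on the path. This is a walk, with $\pi_i$ the sum of the coordinates in the first summand. The step taken when following an edge $e$ depends only on $e$, and we denote it by $\delta^e$.

\begin{observation}\label{obs:hull}
Let $z\in Z$. If $z_i$ is a state for some row $i$ that is active everywhere, then $z$ encodes a configuration, not necessarily a valid one.
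\end{observation}

\begin{proof}
Write $z=\sum_j\enc(\gamma^j,x^j)$. Row $i$ shows that exactly one vertex $\gamma$ occurs an odd number of times among the $\gamma^j$. Hence $z=\enc(\gamma,\sum_jx^j)$.
\end{proof}

\subsection{A Single Parity Check}

For Lemma~\ref{lem:main} we take $q=a=2$, $s=1$, and $D=(k-1)h$. Write each $p\in\{1,\dots,D\}$ as $p=(j(p)-1)(k-1)+i(p)$ with $1\le i(p)\le k-1$. Thus $(i(p),j(p))$ runs through the entries in the first $k-1$ rows, column by column. Let $g_p$ be the matrix with ones in the entries $(i(p),j(p))$ and $(k,j(p))$ and zeros elsewhere, and let $\gen_p=\{0,g_p\}$. Then $\code$ is the space of matrices whose rows sum to zero.

The rows active at a vertex of level $p$ are $1$, $k$, $i(p)$, and $i(p+1)$, where $i(0)$ and $i(D+1)$ are omitted. This choice ensures that
\begin{equation}\label{eq:active}
\text{if $(g_e)_i\ne0$, then row $i$ is active at both ends of $e$.}
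\end{equation}

The next lemma is the heart of the proof. It says that Player~1 gains nothing by making unrelated moves in $k-1$ rows and an arbitrary jump in the remaining row.

\begin{lemma}\label{lem:rigid}
Let $z=z^t$, and let $z'\in Z$ be a vector all of whose components are states. Suppose that for all rows $i$ except possibly one row $i^*$, either $z_i=z'_i$ or $\{z_i,z'_i\}$ is a move. Then $z'=z^{t'}$ for some $t'$ with $|t-t'|\le1$.
\end{lemma}

\begin{proof}
Let $z=\enc(\gamma,x)$. By Observation~\ref{obs:hull} we have $z'=\enc(\gamma',x')$ with $x'\in\code$. Rows $1$ and $k$ are active everywhere, and one of them is not $i^*$. So either $\gamma'=\gamma$, in which case we put $g=0$, or $e=\gamma\gamma'$ is an edge of $Q$, in which case we put $g=g_e$.

We claim that $x'_i=x_i+g_i$ for all $i\ne i^*$. Suppose first that row $i$ is active at both $\gamma$ and $\gamma'$. If $\gamma=\gamma'$, then $\{z_i,z'_i\}$ is not a move, because $Q$ has no loops, and so $x'_i=x_i$. If $\gamma\ne\gamma'$, then it is a move. It can only come from the edge $e$, and so $x'_i=x_i+g_i$. Suppose now that row $i$ is inactive at $\gamma$ or at $\gamma'$. Then $g_i=0$ by~\eqref{eq:active}. If $\{z_i,z'_i\}$ is a move, then it comes from an edge with an end at which row $i$ is inactive, so $x'_i=x_i$ by~\eqref{eq:active} again. If it is not a move, then $z_i=z'_i$. The claim follows.

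The matrix $x+x'+g$ lies in $\code$ and vanishes outside one row. It is therefore zero. So $(\gamma',x')$ is equal or adjacent to $(\gamma,x)$, and by Lemma~\ref{lem:counter}(a) it remains to show that it is valid. By Lemma~\ref{lem:counter}(b) we may assume that $\lev(\gamma)=p$ and $\lev(\gamma')=p-1$. Then $x'\in\code_p$, and $x'\in\code_{p-1}$ holds if and only if the entry $(i(p),j(p))$ of $x'$ is zero. Row $i(p)$ is active at $\gamma'$, and $z'_{i(p)}$ is a state. So $x'$ agrees in this row with the matrix of some valid configuration at $\gamma'$. That matrix lies in $\code_{p-1}$, and hence the entry is zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We show that $\tau(S)=\{t: S\text{ holds }z^t\}$ is a $(k+1,1)$-clock. Conditions \ref{C1} and~\ref{C2} are clear. Suppose that $|S|\le k+1$ and that $S$ holds both $z^t$ and a vector $z'\in Z$. Then $S$ contains an object of every row, and exactly one object of every row but at most one. Such a unique object covers both $[z^t_i]$ and $[z'_i]$, so these states are equal or form a move. By Lemma~\ref{lem:rigid}, $z'=z^{t'}$ with $|t-t'|\le1$. This gives~\ref{C3}. It also gives~\ref{C4}, because by Observation~\ref{obs:block} a blocking proper subset of $S$ holds some $z'\in Z$.

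Next we bound the size of the core. There are four edges between levels $p-1$ and $p$. By~\eqref{eq:active}, following one of them changes only the rows $1$, $k$, $i(p-1)$, $i(p)$, and $i(p+1)$. The resulting move of row $i$ is determined by the edge and by $x_i$, where $x\in\code_{p-1}$ is the matrix on level $p-1$. This matrix vanishes beyond column $j(p)$, which leaves at most $2^{j(p)}$ possibilities for $x_i$. The one edge within level $D$ changes at most three rows. So every step has at most five non-zero components, and the number of moves is at most
\begin{equation}
20\sum_{p=1}^D2^{j(p)}+3\cdot2^h\ \le\ 20(k-1)2^{h+1}+3\cdot2^h\ \le\ 40k2^h .
\end{equation}
Every row changes at some time, so every core variable occurs in a move clause. There are $4D+1$ step clauses. Hence the core has size $O(k2^h)$. Since $2^D<T/2$ by Lemma~\ref{lem:counter}(a), Lemma~\ref{lem:walk} completes the proof.
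\end{proof}

\subsection{Reed--Solomon Codes}

For Lemma~\ref{lem:robust} we use a Reed--Solomon code of length $k$ over $\F_q$. Its words are the lists of values, at $k$ fixed distinct points, of the polynomials of degree less than $k-c$. Let $D=h$, and let $\gen_p$ consist of the matrices that have a code word in column $p$ and zeros elsewhere. Then $a=q^{k-c}$, and
\begin{equation}\label{eq:mds}
\text{a column of a matrix in $\code$ that vanishes in $k-c$ rows is zero.}
\end{equation}
All rows are now active everywhere, so that $\delta^e_i=(\unit_\gamma+\unit_{\gamma'},(g_e)_i)$ for $e=\gamma\gamma'$.

We take $s=c+2$. Then a connected subgraph of $Q$ with at most $c+1$ edges contains at most one main vertex. (Long subdivisions serve the same purpose in~\cite{Ope26}, which studies the time needed to decide $k$-WL equivalence.) Moreover, every cycle of $Q$ has more than $2(c+1)$ edges. Call a set of at most $c+1$ edges \emph{short}. If the first parts of the vectors $\delta^e_i$ over a short set sum to $\unit_\gamma+\unit_{\gamma'}$, then this set is a forest whose only possible vertices of odd degree are $\gamma$ and $\gamma'$. It is therefore the unique short path between $\gamma$ and~$\gamma'$, which is empty if $\gamma=\gamma'$.

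\begin{proof}[Proof of Lemma~\ref{lem:robust}]
We show that $\tau(S)=\{t: z^t\in\spn S\}$ is a $(k+c,c+1)$-clock. Again \ref{C1} and~\ref{C2} are clear.

Let $S$ be a blocking set of at most $k+c$ core objects, and let $E$ be the set of edges of $Q$ whose step clause is in $S$. Call a row \emph{single} if exactly one object of $S$ belongs to it. By Observation~\ref{obs:block} we have $|E|\le c$, at least $k-c$ rows are single, and the object of a single row is a state variable or a move clause. Hence for every $z\in\spn S\cap Z$ and every single row $i$ we can write
\begin{equation}\label{eq:single}
z_i=u_i+\sum_{e\in E_i}\delta^e_i ,
\end{equation}
where $E_i\subseteq E$ and $u_i$ is a state covered by the object of row $i$.

For~\ref{C4} it suffices to show that every such $S$ has $\tau(S)\ne\emptyset$. Take $z\in\spn S\cap Z$. Adding steps $\delta^e$ with $e\in E$ keeps $z$ in this set. By~\eqref{eq:single} we can add such steps so that one component becomes a state, and then $z=\enc(\gamma,x)$ by Observation~\ref{obs:hull}. If the component of $\gamma$ in the graph $(V(Q),E)$ contains a main vertex, we add the steps along a path to it, so that $\gamma$ becomes this vertex. Now all vertices of the component other than $\gamma$ are inner vertices.

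Apply~\eqref{eq:single} to this $z$ and any single row $i$. The state $u_i$ comes from a valid configuration at some vertex $\gamma_i$, and $E_i$ is a path from $\gamma_i$ to $\gamma$. When we follow this path from that configuration, we only ever leave inner vertices. By Lemma~\ref{lem:counter}(b) we arrive at a valid configuration at $\gamma$, and by~\eqref{eq:single} its matrix agrees with $x$ in row $i$. So all single rows of $x$ vanish beyond column $\lev(\gamma)$. By~\eqref{eq:mds} so do all other rows. Thus $(\gamma,x)$ is valid and $\tau(S)\ne\emptyset$.

For~\ref{C3}, suppose that $z^t=\enc(\gamma,x)$ and $z^{t'}=\enc(\gamma',x')$ lie in $\spn S$. Then $S$ blocks. The two states of a move of row $i$ differ by some $\delta^e_i$. So by~\eqref{eq:single}, for every single row $i$ the vector $z^t_i+z^{t'}_i$ is the sum of the $\delta^e_i$ over a short set of edges. This set is the unique short path $\Pi$ between $\gamma$ and $\gamma'$, and hence does not depend on $i$. By~\eqref{eq:mds} we get $x'=x+\sum_{e\in\Pi}g_e$. Let $\gamma^*$ be the main vertex on $\Pi$, or any vertex of $\Pi$ if there is none. Follow $\Pi$ to $\gamma^*$ from $(\gamma,x)$ and from $(\gamma',x')$. By Lemma~\ref{lem:counter}(b) we meet only valid configurations, and we end in the same one. Therefore $|t-t'|\le c+1$.

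Finally, there are $O_k(1)$ edges at each level $p$. Each of them gives one step and at most $q^p$ moves per row, so the core has size $O_k(q^h)$. Since $T\ge3(c+2)a^h$, we have $a^h<T/(2(c+1))$, and Lemma~\ref{lem:walk} completes the proof.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have determined the worst-case number of refinement steps of $k$-WL, and with it the worst-case quantifier depth of $\FC^{k+1}$, up to the constant in the base of $(\Theta(n/k))^{k-1}$. Sparse graphs are in this sense as hard as arbitrary $k$-ary structures. Our graphs have bounded average degree but not bounded maximum degree, and we do not know whether the exponent $k-1$ can be reached with bounded degree.

Theorem~\ref{thm:tradeoff} settles the trade-off between variables and depth only for $c\le k/2$. For larger $c$, the upper bound stays at $O_k(n^{\lceil k/2\rceil})$ while our lower bound continues to fall. A single walk will not help once $c>k$, since Player~1 can then hold two of its vectors at once and perform a binary search. For structures of large arity, depth $n^{\Omega(k)}$ is known to be necessary even with many more variables~\cite{GLN25}. It would be interesting to find the right exponent in this range, especially for graphs.

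Finally, our lower bounds apply to $\FO^{k+1}$, but the matching upper bounds rely on counting. We leave open whether depth $O_k(n^{k-1})$ always suffices in $\FO^{k+1}$ as well.

\appendix

\section{Matching Upper Bounds}\label{app:upper}

Here we prove Lemma~\ref{lem:upper}. As in~\cite{LPS19,GLN25}, we view colourings as spaces of matrices. We use the following results of D\"oring and Neuen, which are stated in Sections~2.1 and~2.2 of their paper.

\begin{theorem}[\cite{DN26}]\label{thm:dn}
\begin{enumerate}[label=(\alph*)]
\item Let $V_0\subsetneq\dots\subsetneq V_r$ be linear spaces of complex $N\times N$ matrices that contain the identity and are closed under conjugate transposition. Suppose that for every $j$ the product of any two matrices in $V_{j-1}$ lies in $V_j$. Then $r\le5(N-1)$.
\item On an $n$-element structure of arity at most $k$, the algorithm $k$-WL takes at most $5(n-1)$ steps if $k=2$, and at most $3n^{k-2}+5n\sum_{j=1}^{k-2}\binom nj$ steps if $3\le k<n$.
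\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:upper}(a)]
Let $A$ and $B$ be the disjoint domains of the two structures. Call two tuples in $A^k\cup B^k$ \emph{$r$-equivalent} if they satisfy the same $\FC^{k+c}$ formulas of depth at most $r$. Let $V_r$ be the space of complex functions on $A^k\cup B^k$ that are constant on the equivalence classes. We regard a function $f$ as a block diagonal matrix of order $2n^{k-c}$. There is one block for each $(k-2c)$-tuple $\vec u$ in either structure. Its rows and columns are indexed by the $c$-tuples $\vec v$ and $\vec w$ of that structure, and its entries are $f(\vec u,\vec v,\vec w)$.

Each $V_r$ contains the identity. It is closed under conjugate transposition, because variables can be renamed. The product is given by
\begin{equation}
(fg)(\vec u,\vec v,\vec w)=\sum_{\vec y}f(\vec u,\vec v,\vec y)\,g(\vec u,\vec y,\vec w).
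\end{equation}
If $f$ and $g$ are indicator functions of $r$-equivalence classes, this counts the $c$-tuples $\vec y$ that satisfy a formula of depth $r$. Every value of this count can be expressed with $c$ further levels of counting quantifiers and with $k+c$ variables in all. So the product of two matrices in $V_r$ lies in $V_{r+c}$.

Theorem~\ref{thm:dn}(a), applied to $V_0,V_c,V_{2c},\dots$, yields an $r\le10cn^{k-c}$ with $V_r=V_{r+1}$. The result of applying one refinement step to the partition into $r$-equivalence classes is determined by $(r+1)$-equivalence. So this partition is stable. As it refines $\chi_0$, it refines every $\chi_j$. By~\ref{W1}, some class therefore has different sizes in the two structures. This is expressed by a sentence of depth at most $r+k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}(b)]
For $k=2$ this is Theorem~\ref{thm:dn}(b). The same theorem covers the case $k\ge3$ and $n\ge k^k$, since then $n^{k-2}\le(n/k)^{k-1}$, and since $\sum_{j\le k-2}\binom nj\le(en/(k-2))^{k-2}$. So let $k\ge3$ and $n<k^k$.

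Define $V_r$ as above for a single structure and $c=1$. By~\ref{W1}, it consists of the functions that are constant on the colour classes of $\chi_r$. Let $\Alg_r$ be the algebra generated by $V_r$. It has dimension at most $n^k$, so it is spanned by products of at most $n^k$ matrices from $V_r$. Hence $\Alg_r\subseteq V_{r+L}$ for $L=\lceil k\log_2n\rceil$. If $\Alg_{r+L+1}=\Alg_r$, then $V_{r+L+1}\subseteq V_{r+L}$, and the algorithm has stabilized. So it takes at most $(L+1)m$ steps, where $m$ is the number of distinct algebras among the $\Alg_r$.

Up to here we have followed~\cite{GLN25}. To bound $m$, we use the group $\Gamma$ of permutations of the first $k-2$ coordinates. It permutes the blocks and acts on every $\Alg_r$ by automorphisms. There are $\binom{n+k-3}{k-2}$ orbits of blocks. Let $N=n\binom{n+k-3}{k-2}$ and $\omega=1+\log_2|\Gamma|$.

\begin{claim}\label{claim:chain}
We have $m\le2N(\omega+1)$.
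\end{claim}

Given the claim, note that $L$ and $\omega$ are polynomial in $k$, because $n<k^k$. Also $N\le n(2n)^{k-2}/(k-2)!$. So the number of steps is at most $2^{O(k)}(n/k)^{k-1}$, as required.

To prove the claim, choose one block from each orbit, and let the algebras act on $M=\mathbb C^N$ through these blocks. For a module $Y$ and $\sigma\in\Gamma$, let $Y^\sigma$ be the module on the same space in which $f$ acts as $\sigma(f)$ does on $Y$. Then $\bigoplus_\sigma M^\sigma$ is faithful. Each algebra $\Alg$ in the chain is closed under conjugate transposition, and so is semisimple. Starting with the largest algebra and going down, choose for each $\Alg$ a decomposition of $M$ into simple $\Alg$-modules, by splitting the summands of the previous decomposition. At most $2N$ different summands appear in this process.

Fix $\Alg$. Call two of its summands $Y,Y'$ \emph{related} if $Y'\cong Y^\sigma$ for some $\sigma$. Let $\iota(Y)$ be the index in $\Gamma$ of the subgroup $\{\sigma: Y^\sigma\cong Y\}$. This is the number of isomorphism types among the $Y^\sigma$, so related summands have the same $\iota$. Every simple $\Alg$-module occurs in a faithful module. By Wedderburn's theorem,
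\begin{equation}\label{eq:wedderburn}
\dim\Alg=\sum_Y\iota(Y)(\dim Y)^2 ,
\end{equation}
where $Y$ ranges over representatives of the classes of related summands. Give the class of $Y$ the weight $1+\log_2\iota(Y)$, which lies between $1$ and $\omega$, and let $\Phi(\Alg)$ be the total weight.

Now pass from $\Alg$ to the next smaller algebra $\Alg'$, and suppose that $\nu$ new summands appear. An isomorphism of $\Alg$-modules is also one of $\Alg'$-modules. So summands that are not split stay related if they were related, and their subgroups can only grow. At most $\nu$ classes consist of new summands only. Hence $\Phi(\Alg')\le\Phi(\Alg)+\nu\omega$. If $\nu=0$, then by~\eqref{eq:wedderburn} the dimension can drop only because two classes merge or because some subgroup grows. In either case $\Phi$ drops by at least $1$. So we always have
\begin{equation}
\Phi(\Alg')\le\Phi(\Alg)+\nu(\omega+1)-1 .
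\end{equation}
At the start, $\Phi$ is at most $\omega$ times the number of summands, and at the end it is at least $1$. Summing over the chain gives $1\le2N(\omega+1)-(m-1)$. This proves Claim~\ref{claim:chain} and the lemma.
\end{proof}

\end{document}
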